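\documentclass[10pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}{Remark}

\def\p{\partial}
\def\e{\varepsilon}
\def\Om{\Omega}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\W{\mathcal W}
\def\N{\mathcal N}
\def\T{\mathcal T}
\def\fs{\mathfrak s}
\def\fn{\mathfrak n}
\def\fa{\mathfrak a}
\def\fm{\mathfrak m}
\DeclareMathOperator{\supp}{supp}

\title{Failure of the energy equality for the Navier--Stokes equations\\ with a force in $C_c^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a suitable Leray--Hopf solution of the three-dimensional Navier--Stokes equations for which the energy inequality is strict. The viscosity is any fixed positive number, the fluid starts from rest, and the force is smooth and compactly supported in space and time. The solution is smooth except at one point of space on a Cantor set of times, and a positive amount of kinetic energy disappears on this set. The dimension of the Cantor set can be arbitrarily close to $1/2$, so the classical bound on the set of singular times is sharp for smooth forces.
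\end{abstract}

\section{Introduction}
We study the forced Navier--Stokes equations in $\mathbb R^3$ with viscosity $\nu>0$,
\begin{equation}\label{NS}
\p_tu+u\cdot\nabla u+\nabla p-\nu\Delta u=f,\qquad \nabla\cdot u=0,\qquad u(\cdot,0)=0 .
\end{equation}
A smooth decaying solution satisfies the energy equality
\begin{equation}\label{EE}
\frac12\int|u(x,t)|^2dx+\nu\int_0^t\!\!\int|\nabla u|^2=\int_0^t\!\!\int f\cdot u .
\end{equation}
The global weak solutions of Leray \cite{Le} and Hopf are only known to satisfy \eqref{EE} with $\le$. Whether the inequality can be strict is one of the oldest questions about them. It asks whether a viscous fluid can lose energy by a mechanism other than viscosity. Equality holds if $u\in L^4_{t,x}$ \cite{Li}, and many refinements of this criterion are known; see \cite{LS}. A second question from the same theory concerns the set of singular times. Its Hausdorff dimension is at most $1/2$ \cite{Le,Sc1}, and one would like to know whether this can be improved.

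Both questions are empty unless singularities exist. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} produced them for weak fractional dissipation, with a force in a well-posedness class. OpenAI \cite{OAI} then produced one for \eqref{NS} with a smooth force. We answer both questions in the latter setting.

\begin{thm}\label{thm}
Let $\nu>0$ and $D<1/2$. There exist $f\in C_c^\infty(\mathbb R^3\times(0,\infty))$, a compact set $\T\subset(0,\infty)$ of Hausdorff dimension greater than $D$, a nonzero, non-atomic, positive measure $\mu$ on $\T$, and a distributional solution of \eqref{NS} with compact support in $\mathbb R^3\times(0,\infty)$ and
\[
u\in C_tL^2_x\cap L^2_tH^1_x,\qquad p\in L^{3/2}_{t,x},
\]
with the following properties.

(i) The solution is smooth outside $\Sigma=\{0\}\times\T$, and $u$ is unbounded near every point of $\Sigma$.

(ii) In the sense of distributions,
\[
\p_t\tfrac12|u|^2+\nabla\cdot\big((\tfrac12|u|^2+p)u\big)-\nu\Delta\tfrac12|u|^2+\nu|\nabla u|^2-f\cdot u=-\delta_0\otimes\mu .
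\]
In particular $u$ is a suitable Leray--Hopf solution, and the right side of \eqref{EE} exceeds the left side by $\mu([0,t])$, which is positive for $t\ge\max\T$.
\end{thm}

\begin{rem}
The energy is continuous in time, so none is lost at the first singular time itself. We do not claim uniqueness after that time, and we prove nothing about $f=0$. A divergence-free force is obtained by moving the gradient part of $f$ into the pressure; it is still smooth, but no longer compactly supported in $x$.
\end{rem}

\subsection{Previous results on singularities and on the energy balance}
\begin{itemize}
\item The constructions \cite{CM,CMZ} place ever smaller vortices inside one another, each driven by the previous ones, and assign the error to the force. We keep this scheme.
\item The solution of \cite{OAI} is a slender collapsing vortex with one singular point. Its missing Reynolds stress is supplied by pulses that grow from negligible size through a centrifugal instability \cite{LSt,LH} and then decay by viscosity. Lei and Ren explain and simplify the proof in \cite{LR1,LR2,LR3}. The energy in the collapsing region tends to zero there, and \eqref{EE} holds up to the singular time.
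\item Scheffer \cite{Sc2} and O\.za\'nski \cite{Oz} constructed singular and energy-losing solutions of the Navier--Stokes \emph{inequality}, where the force is only required to oppose the velocity. Cheskidov and Luo \cite{CL} violate the energy balance with forces too rough for the Leray theory. Buckmaster, Colombo and Vicol \cite{BCV} obtain fractal sets of singular times outside the Leray--Hopf class.
\item The loss of energy at a singularity is studied in \cite{LS} and posed as a target in \cite{PG}. Related cascades in model equations are in \cite{CDP}.
\end{itemize}

\subsection{Details about the proof}
\subsubsection{Strategy of the proof}
We first construct a singular axisymmetric flow whose residual is the radial divergence of a stress. We then realize this stress by pulses, up to an error that vanishes to infinite order on $\Sigma$. That error, together with a cutoff error, is the force.

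The second step follows \cite{OAI}. The pulses, the cone of stresses they produce, their separation by an auxiliary variable, the five radial moments, and the use of a rapidly oscillating shear to reach the cone all come from there; see also \cite{LR1,LR2}. The theorems of those papers concern one self-similar profile, so we prove the versions we need (Lemmas \ref{repair} and \ref{shear}, Proposition \ref{pulses}). Lemma \ref{radial} and Section \ref{construction} are new. The use of oscillations to carry an energy flux is in the spirit of convex integration; see \cite{DK}.

\subsubsection{Challenges in the proof}
Pulses can only take energy from the mean flow. In a self-similar collapse they take a fixed fraction at each scale, so nothing reaches the singularity. We avoid this with three devices.

First, where the vortex is centrifugally stable, an oscillating stress can move energy radially at no cost (Lemma \ref{radial}). Second, a very thin, fast jet on the axis can carry a large axial energy flux while holding almost no energy. A vortex can therefore transmit far more energy than it contains or dissipates. Third, the energy is sent down in many small portions, one after another, so that no vortex has to store it. This is why there are infinitely many singular times. It also means that each vortex must be removed again after use.

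\subsubsection{Nested jets}
Our building block is a swirling jet bounded by a thin shear layer, which we call its wall. It is created inside the core of a larger jet, its parent. It contracts, and on a short segment it doubles the circulation of the parent. During a short window it serves as a parent itself, to many children in succession. Then its history is reversed and it disappears.

\subsubsection{Constrained choice of the parameters}
A jet of level $n$ has cross-section $\lambda^n$ and circulation $2^n$, so its Reynolds number is $2^n$. It lives slightly less than its viscous time $\lambda^n$. Its length is its speed times its lifetime, roughly $2^n\lambda^{n/2}$, and its energy is $E_n\approx8^n\lambda^{n/2}$. Each jet dissipates $O(E_n)$.

We choose the number $\N_n$ of jets of level $n$ so that $\N_nE_n\asymp n^{-2}$. The total viscous cost is then summable. To pass one unit of energy through level $n$, each jet must transmit $n^2$ times its own energy. This costs only powers of $n$, which are harmless next to the Reynolds number. The singular times have dimension
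\begin{equation}\label{dim}
\lim_{n\to\infty}\frac{\log\N_n}{n\log(1/\lambda)}=\frac12-\frac{3\log2}{\log(1/\lambda)} .
\end{equation}

\subsection{Outline of the paper}
Section \ref{slender} contains the tools for slender axisymmetric flows. Section \ref{velocity} realizes a stress by pulses. In Section \ref{construction} we construct the flow and prove Theorem \ref{thm}.

\section{Slender flow estimates}\label{slender}
By rescaling $x$ we take $\nu=1$. We use cylindrical coordinates and put $s=r^2/2$.

\subsection{Scales}
A positive sequence is \emph{moderate} if it is at most $2^{o(n)}$, and \emph{negligible} if it is $O(2^{-kn})$ for every $k$.

\begin{lem}\label{slow}
Given moderate sequences $M^{(1)},M^{(2)},\dots$, there are an increasing moderate sequence $N_n$ with $N_{n+1}/N_n\to1$ and integers $i_n\to\infty$ such that $M_n^{(i)}\le N_n^{1/2}$ for $i\le i_n$ and large $n$, and $N_n^{-i_n}$ is negligible.
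\end{lem}
\begin{proof}
Let $i_n\to\infty$ so slowly that $M^{(i)}_n\le2^{n/i_n}$ for $i\le i_n$. Let $\log_2N_n$ be an increasing concave majorant of $2n/\sqrt{i_n}$ that is $o(n)$.
\end{proof}
We use this to sum formal series in $1/N_n$ with moderate coefficients. If each term is switched on, by a smooth cutoff in the level, only when the needed bounds are among the first $i_n$, then a residual that vanishes formally becomes negligible.

Fix a small $\lambda>0$, a number $\vartheta\in[\lambda^{1/10},1/10]$, and a sequence $\nu_n\to0$ with $3/4\le\nu_{n+1}/\nu_n\le1$ and $1/\nu_n$ moderate. They are chosen in Section \ref{construction}. Put
\[
\tau_n=\nu_n\lambda^n,\qquad \ell_n=2^n\lambda^{-n/2}\tau_n,\qquad E_n=4^n\ell_n ,
\]
and interpolate the logarithms of such sequences smoothly to real $n$.

A \emph{cell} $I$ of level $n$ is a rectangle $|z|\le\ell_n$, $|t-t_I|\le\tau_n$. Its \emph{window} is the concentric rectangle smaller by the factor $\vartheta$. We start with one cell of a large level $n_0$, with $t_I=1$. All cells of level $n$ have the same number of children. These are cells of level $n+1$ with centers equally spaced in $|t-t_I|\le\vartheta\tau_n/2$. We choose their number recursively, comparable to $\lambda^{-1/2}$, so that the total number $\N_n$ of cells of level $n$ satisfies $\N_nE_n\asymp n^{-2}$. The children are well separated and lie well inside the window. The times lying in cells of every level form a homogeneous Cantor set $\T$, whose dimension is \eqref{dim}.

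Let $\fn(t)=n_0+\sum_I\chi((t-t_I)/\tau_n)$, where $\chi=1$ on $[-\frac12,\frac12]$ and is supported in $(-1,1)$, and let $\ell(t)=\ell_{\fn(t)}$. Take smooth positive functions $h_0,h_1$ equal to $|x|$ for $|x|\ge4$. Let $h_0$ be even and nondecreasing in $|x|$, and let $h_1$ have a single critical point, a nondegenerate minimum at $x=1$. Define
\[
\ell_{\fn_i(z,t)}=\ell(t)\,h_i(z/\ell(t)),\qquad q=\lambda^{\fn_0},\qquad d=q\,h_0(s/q).
\]
The function $d\asymp s+q$ extends smoothly to the complement of $\Sigma$. \emph{All statements below concern the region where $d$ is small.}

Where $d\asymp\lambda^n$ we use the \emph{units of level $n$}: $\lambda^n$ for $s$, $\ell_n$ for $z$, $\tau_n$ for $t$, and $2^n\lambda^{-n/2}$ for $u_\theta$ and $u_z$. A function is \emph{moderate} if, in these units, each of its derivatives is bounded by a moderate sequence. Negligible functions are defined likewise. A strict inequality holds \emph{moderately} if the inverse of its margin is moderate. Constants may depend on $\lambda$ unless we say otherwise.

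\subsection{Fluxes}
An axisymmetric divergence-free field is determined by $\Om=u_\theta/r$ and $W=u_z$, through $ru_r=-\psi_z$ with $\psi=\int_0^sW\,ds$. Put $\Gamma=2s\Om$ and
\begin{equation}\label{JK}
J=-\p_t\!\int_0^s\!\Gamma-\p_z\!\int_0^s\!W\Gamma+\psi_z\Gamma,\qquad
K=-\p_t\psi-\p_z\!\int_0^s\!(W^2+p)+\psi_zW .
\end{equation}
A \emph{flow} is a triple $(\Om,W,p)$ with $\Om>0$ and $p_s=\Om^2$, such that these functions and $\psi,J,K$ are moderate. With $D_t=\p_t+W\p_z-\psi_z\p_s$, we have $D_t\Gamma=-J_s$ and $D_tW+p_z=-K_s$. On the axis,
\begin{equation}\label{axis}
J/s^2=-(D_t\Om-\Om W_z),\qquad K/s=-(D_tW+p_z).
\end{equation}

Let $a=-\Om_s$ and $b=-W_s$. In the plane spanned by $e_\theta,e_z$ put
\[
S=(2sa,rb),\quad F=(2\Om,0),\quad \mathcal I=(J/2s,K/r),\quad T=\mathcal I-\nu_nS,\quad \kappa=\frac{|S|^2}{F\cdot S}.
\]
Here $S$ is minus the shear, and $\nu_nS$ is the viscous stress in the units of level $n$. So $T$ is the stress that the pulses must supply. The Navier--Stokes residual of a flow is $-(r^{-2}\p_r(r^2T_\theta),\,r^{-1}\p_r(rT_z))$, apart from the axial viscosity and the radial inertial and viscous terms. These are smaller by $4^{-n}$, up to a moderate factor.

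With $e=\frac12W^2+s\Om^2$, the dissipation $\D=\mathcal I\cdot S=Ja+Kb$ satisfies
\begin{equation}\label{energy}
\D=-e_t-\p_z\big(W(e+p)\big)-\p_s\big(J\Om+KW-\psi_z(e+p)\big).
\end{equation}

We always assume $a>0$. A flow is \emph{stable} at a point if $\kappa<1$, that is, $b^2<a\Gamma_s$. For $b=0$ this says that $\Om$ decreases and $\Gamma$ increases, a convex condition. It is \emph{admissible} if $\kappa>1$ and
\begin{equation}\label{cone}
T\cdot S>0,\qquad(\kappa-1)(T\cdot S^\perp)^2<(T\cdot S)^2 .
\end{equation}
The second inequality is equivalent to $(T^\perp\cdot S)^2<|T|^2F\cdot S$. A flow is \emph{weakly admissible} if $(\mathcal I-\nu_nF)\cdot S>0$ and \eqref{cone} holds wherever $\kappa\ge1$. At a stable point this only requires $\D>\nu_nF\cdot S$.

\subsection{Three ways to modify a flow}
A perturbation at one level must not be felt, through the integrals in \eqref{JK}, at much larger radii. Let $\sum\chi_n(d)=1$, with $\chi_n$ supported in $(\lambda^{n+1},\lambda^{n-1})$. All our flows have the following property, for a fixed integer $n_1$. For each $(z,t)$ that meets $\supp\chi_n$, on the \emph{repair interval} $s\in\lambda^{n-n_1}[\frac14,\frac13]$ the flow is close in $C^0$ to one with $\Gamma=cs^{2/3}$ and $W$ constant.

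\begin{lem}\label{repair}
Let $(\delta\Om,\delta W,\delta p)$ be a moderate perturbation of a flow, small on the repair intervals. Put $\pi=\delta(\Om^2)-\p_s\delta p$ and
\[
\rho=\big(\delta\Gamma,\ \delta W,\ \delta(W\Gamma),\ \delta(W^2)+\delta p-s\pi,\ \pi\big),\qquad \mu_n(z,t)=\int\chi_n\rho\,ds .
\]
If the $\mu_n$ are small, we obtain a flow by adding bumps of size $O(|\mu_n|)$ on the repair intervals and a pressure that vanishes on the axis. At each point, the changes of the integrals in \eqref{JK} involve only boundedly many of the $\chi_n\rho$ and of the bumps.
\end{lem}
\begin{proof}
Consider the linearizations of the five integrals with respect to bumps $(\delta\Gamma,\delta W)$ on a repair interval. A linear relation among them reads
\[
c_2+c_3\Gamma+2c_4W=0,\qquad c_1+c_3W-c_4\Om+c_5\Om/s=0 .
\]
If $\Gamma=cs^{2/3}$ and $W$ is constant, all $c_i$ vanish. By the inverse function theorem, five bumps on the $n$th interval can be chosen so that their contribution to $\int\rho\,ds$ is $-\mu_n$. The total density is now a sum of pieces, each supported at boundedly many levels and of integral zero. So its primitive from the axis is local. Add the primitive of the fifth component to the pressure. The primitive of the fourth then gives the change of $\int_0^s(W^2+p)$, after an integration by parts.
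\end{proof}
We take $\delta p=0$ unless we say otherwise, so the pressure on the axis is kept. If the perturbation and its first $(z,t)$ derivatives are small, then so are the changes of $J$ and $K$. Away from the support of the perturbation, smallness in $L^1(ds)$ is enough.

In the next two lemmas, \emph{small} means bounded by the inverse of any moderate sequence given in advance.

\begin{lem}\label{radial}
Let $\mathcal F$ be a moderate function. Suppose that in a neighborhood of its support, of moderate inverse width, $d/s$ is moderate and the flow is moderately stable. Then there is a flow with dissipation $\D+\p_s\mathcal F$, up to a small error. The changes of $\Om,W,p,a,b$ are small. Outside the neighborhood the changes of $J,K$ are small, and between the axis and the neighborhood nothing changes.
\end{lem}
\begin{proof}
Write $\mathcal F=\tilde\chi^2(M+\mathcal F)-\tilde\chi^2M$, with a cutoff $\tilde\chi$ and $M$ large and moderate. Split each term by a partition $\sum\tilde\chi_n^2=1$ in the level. Treating even and odd levels and the two signs in turn, we may assume that
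\[
\mathcal F=\pm\tfrac12y^2\big(b^2/2s+a^2\big)
\]
with $y$ moderate and supported at one level. Let $N$ be large and moderate, and put
\[
(\delta\Gamma,\delta W)=\p_sY,\qquad Y=N^{-4}y\,(b,-a)\cos\varphi,\qquad\varphi=Ns\pm N^7t .
\]
We omit moderate factors independent of $N$. Then $\delta\Om,\delta W=O(N^{-3})$ and $\delta a,\delta b=O(N^{-2})$. By \eqref{JK}, $(\delta J,\delta K)=-\p_tY+O(N^{-3})$. Since $Y\cdot(a,b)=0$, the change of $\D$ is
\[
\p_tY_1\,\p_s\big(\p_sY_1/2s\big)+\p_tY_2\,\p_s^2Y_2+O(N^{-1}).
\]
Its mean in $\varphi$ is $\p_s\mathcal F+O(N^{-1})$. Its oscillating part $\mathcal R$ is $O(N)$.

Add $(\tilde{\mathcal R}/a,0)$ to $Y$, where $\pm N^7\p_\varphi\tilde{\mathcal R}=\mathcal R$ and $\tilde{\mathcal R}$ has mean zero. This term is $O(N^{-6})$ and cancels $\mathcal R$. It changes $a$ by $O(N^{-4})$ and $J$ by $O(N)$, so the new cross terms are $O(N^{-1})$.

Finally apply Lemma \ref{repair}. The densities are polynomial in the perturbation. Their nonzero harmonics in $\varphi$ have $s$-integrals $O(N^{-30})$, by integration by parts. Their zero harmonics are $O(N^{-6})$ and vary slowly. The same holds for the perturbation of the linearized moments. So the bumps and their first derivatives are $O(N^{-6})$, and they change $\D$ by $O(N^{-3})$.
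\end{proof}

\begin{lem}\label{shear}
Suppose that a flow is moderately weakly admissible for $s\ge s_0(z,t)$, where $d/s_0$ is moderate, and that $\kappa>1$ moderately for $s$ within a moderately small distance of $s_0$. Then it can be changed in $s>s_0$ so as to become moderately admissible there. The changes of $\Om,W,p,J,K$ are small. At each point, either $S$ changes by a small amount or $|S|\le3|F|$.
\end{lem}
\begin{proof}
Write $S=2\Om\kappa\,(1,x)/(1+x^2)$ with $x=S_z/S_\theta$, and denote the present values by $\bar x,\bar\kappa$. Write $\mathcal I-\nu_nF=(A,B)$, so that $A_1=A+B\bar x>0$ moderately.

For $\eta>0$ let $\chi=1$ where $\bar\kappa\le1+\eta/4$ and $\chi=0$ where $\bar\kappa\ge1+\eta/2$. Put
\[
\kappa_*=\bar\kappa+\chi^2(1+\eta-\bar\kappa),\qquad v=(1+\bar x^2)(\kappa_*/\bar\kappa-1).
\]
Then $\sqrt v$ is smooth. The Poisson kernel $P_\varrho(y)=(1-\varrho^2)/(1-2\varrho\cos y+\varrho^2)$ has mean $1$ and variance $2\varrho^2/(1-\varrho^2)$. Define
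\[
x(y)=\bar x+\frac{A_1}{2B}\big(P_\varrho(y)-1\big),\qquad \varrho=\frac{B\sqrt v}{\sqrt{B^2v+A_1^2/2}} .
\]
This is smooth, also across $B=0$. It has mean $\bar x$ and variance $v$, satisfies $A+Bx\ge A_1/2$, and has a moderate bound independent of $\eta$.

Consider the loop $2\Om\kappa_*(1,x)/(1+x^2)$, parametrized so that its measure is proportional to $(1+x^2)\,dy$. Its mean is the present $S$. Where $\chi=0$ it is constant and admissible. Elsewhere $1+\eta/4\le\kappa_*\le1+\eta$. For the unit vector $\omega$ along the loop we then have $T\cdot\omega=(\mathcal I-\nu_nF)\cdot\omega+O(\eta)$ and $T\cdot\omega^\perp=\mathcal I\cdot\omega^\perp$. So the loop is admissible if $\eta$ is a small enough inverse of a moderate sequence. For such $\eta$ it is constant near $s_0$.

Let $\mathcal K(s,z,t,y)$ be the zero-mean periodic primitive of the difference between the slopes $(\Om_s,W_s)$ on the loop and their mean. Add $\mathcal K(s,z,t,\varphi(s))/\varphi'(s)$ to $(\Om,W)$. Here $\varphi$ depends only on $s$, and $s\varphi'(s)$ is large and moderate in terms of the level of $s$. The slopes follow the loop up to a small error, while the perturbation and its $(z,t)$ derivatives are small. Apply Lemma \ref{repair}.
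\end{proof}

\section{Velocity estimates}\label{velocity}
In this section we use isotropic units at level $n$: length $\lambda^{n/2}$ and velocity $2^n\lambda^{-n/2}$. The viscosity is then $\e=2^{-n}$. A flow depends on $r$ and on the slow variables $\e z,\e t$. Its radial velocity and its stress $T$ are $\e$ times moderate functions. We write $O^k$ for $\e^k$ times a moderate function, and we put $\iota=1/10$.

Let $s_e(z,t)\ge0$ and $w(z,t)>0$ be moderate, with $1/w$ moderate. Put $\beta=\beta_0((s-s_e)/w)$. Here $\beta_0$ is smooth and nondecreasing, vanishes for $x\le0$, equals $e^{-1/x}$ for small $x>0$, and equals $1$ for $x\ge1$.

All errors will carry the weight $\beta$ or $\sqrt\beta$. So they are negligible where $s-s_e\le Cw/n^2$, and we discard them there by a cutoff. In the remaining region $1/s$ is moderate, and the derivatives of $\beta$ are bounded by moderate multiples of $\beta$. Let $\M^k$ be the class of axisymmetric functions on that region whose derivatives are all bounded by moderate multiples of $\e^k\beta$. Identities are understood up to negligible errors.

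We will write axisymmetric residuals $\mathsf R$ in the form
\begin{equation}\label{form}
r\mathsf R_\theta=\p_s\mathcal J_1+\p_ze_1,\qquad \mathsf R_z=\p_s\mathcal J_2+\p_ze_2,\qquad \mathsf R_r=re_3 .
\end{equation}

\begin{prop}\label{pulses}
Let $\bar u$ be the velocity of a flow, and let $\bar p$ differ from its pressure by $O^2$. Suppose that the residual of $(\bar u,\bar p)$ has the form \eqref{form} with
\[
e_i\in\M^2,\qquad\mathcal J+(2sT_\theta,rT_z)\in\M^2,
\]
where $T\in\M^1$ and the pair $(S,T/\e\beta)$ is moderately admissible. Then there is a smooth $(u,p)$ off $\Sigma$, with $\nabla\cdot u=0$ and negligible residual, such that
\[
u=\bar u+\mathsf w+\mathsf v,\qquad p=\bar p+O(\e^{1-2\iota}).
\]
Here $\mathsf w=O(\e^{1/2-o(1)})$ has zero mean in $\theta$, and $\mathsf v=O(\e^{1-2\iota})$ is axisymmetric with $\mathsf v_r=O(\e^{2-\iota})$. The $\theta$-mean of $\mathsf w_r(\mathsf w_\theta,\mathsf w_z)$ is $T+O(\e^{1+\iota/2})$ plus the time derivative of a term $O(\e^{1-\iota})$.
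\end{prop}

\subsection{Separation of the pulses}
We let functions depend periodically on an auxiliary variable $t'$. At the end we set $t'=t+r^\gamma$ in the original units, where $\lambda^{(\gamma-2)/2}=2^{\iota-1}$. In the present units the true derivatives are
\[
\p_t+\p_{t'},\qquad \p_r+\phi'(r)\p_{t'},\qquad\text{where }\phi'=\gamma\e^{-\iota}r^{\gamma-1}.
\]
So a radial derivative costs $\e^{-\iota}$. The classes $O^k$ and $\M^k$ now include bounds on $t'$ derivatives.

Let $M$ be a moderate bound for the first few derivatives of the data and for the inverse margins; we allow $M$ to be replaced by a fixed power of itself. By Lemma \ref{slow}, take a moderate $L=L_n$ exceeding every power of $M$ and of $n$. Cover level $n$ by a lattice of boxes of side $L^{-2}$ in $(r,\e z,\e t)$. Take a partition of unity $\sum\chi_Q^2=1$ over the boxes $Q$ of all levels, so that only consecutive levels overlap. Each box carries two labels $(Q,\pm)$.

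In the original units, let $\Pi_n$ be a power of $2$ comparable to $L$ time units of level $n$. The ratios $\Pi_n/\Pi_{n+1}=2^i$ take finitely many values, with $i\ge1$. Choose an interval $A\subset\mathbb R/\mathbb Z$ disjoint from all these $2^iA$. Color the labels with finitely many colors, so that overlapping labels of one level have different colors. Give each color its own subinterval of $A$. A label is active only when $t'/\Pi_n$ lies in its subinterval, that is, in slots $|t'-c|\le L'$ with $L'\asymp L$. Distinct labels then have disjoint supports.

\subsection{One pulse}
Fix a label. At the center of its box put $e_1=S/|S|$, $e_3=e_1^\perp$ and $\sigma_0=(F\cdot e_1)\sqrt{\kappa-1}$. By \eqref{cone} we can choose $X\in[1,M]$ so that $T$ lies, with a moderate margin, between the two vectors
\begin{equation}\label{dirs}
\sqrt{(\kappa-1)(1+X^2)}\;e_1\mp Xe_3 .
\end{equation}
Put $\mu^2=\sigma_0(1+X^2)^{-3/2}$. Choose an integer $m\ne0$ and a real $k$ such that, at the center of the box,
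\[
\e^{1/2}(m/r,k)=\mu\Big(e_3\pm\frac{X}{2L'|S|}e_1\Big)+O^{1/2}.
\]
With $\omega=m\Om+kW$ and $r_Q$ the central radius, define in each slot
\[
\Theta=m\theta+kz\pm\e^{-1/2}\mu Xr-(t'-c)\,\omega+\int_{r_Q}^r\phi'\omega\,dr .
\]
Then $(\p_t+\bar u\cdot\nabla)\Theta=O^{1/2-\iota}$ and $\nabla\Theta=\e^{-1/2}\xi+O^{1/2-\iota}$, where
\[
\xi=\big(\pm\mu X-\e^{1/2}(t'-c)\omega_r,\ \e^{1/2}m/r,\ \e^{1/2}k\big).
\]
Throughout the box, $x:=\xi_r/\mu=\pm X\big(1+(t'-c)/2L'\big)+O(M/L)$.

For a wave $\mathsf a\,e^{ij\Theta}$ with $j\ne0$, write $\mathsf a_\parallel=(\mathsf a_\theta,\mathsf a_z)$. The leading part of the linearized equation is
\begin{equation}\label{kelvin}
\p_{t'}\mathsf a+\big(-F\cdot\mathsf a_\parallel,\ (F-S)\mathsf a_r\big)+j^2|\xi|^2\mathsf a+ij\xi\pi=\mathsf g,\qquad\xi\cdot\mathsf a=0,
\end{equation}
with pressure $\e^{1/2}\pi e^{ij\Theta}$.

\begin{lem}\label{ode}
For $j=1$ and $\mathsf g=0$, equation \eqref{kelvin} has a real solution $\mathsf b$ whose modulus $\mathcal P$ satisfies $\mathcal P(c)=1$ and $\mathcal P\le2e^{-(t'-c)^2/ML}$. Its derivatives are bounded by moderate multiples of $\mathcal P$. The integral of $\mathsf b_r\mathsf b_\parallel$ over the slot is a positive multiple of the vector \eqref{dirs} plus $O(ML^{-1/4})$; the multiple and its inverse are moderate.

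For any $j\ne0$, if $\mathsf g$ and its derivatives are bounded by moderate multiples of $\mathcal P$, then so is the solution that vanishes at the start of the slot.
\end{lem}
\begin{proof}
Eliminate $\pi$ and use $(\mathsf a_r,\mathsf a\cdot e_1)$ as coordinates on $\xi^\perp$. Apart from the scalar damping $j^2|\xi|^2$, the matrix of the system is
\[
\begin{pmatrix}0&F\cdot e_1/(1+x^2)\\ |S|-F\cdot e_1&0\end{pmatrix}+O(M/L).
\]
The eigenvalues of the first term are $\pm\sigma$, where $\sigma=\sigma_0(1+x^2)^{-1/2}$. In its eigenbasis the undamped system is $y'=(\operatorname{diag}(\sigma,-\sigma)+O(M/L))y$.

The solution starting on the first axis stays in the cone $|y_-|\le ML^{-1}|y_+|$, and it grows at the rate $\sigma+O(M/L)$. In the basis formed by this solution and $(0,1)$, the system is triangular and the other diagonal entry is negative. So no solution grows faster, up to a factor $M$. Include the damping and normalize to get $\mathsf b$. Since $j^2\ge1$, the propagator from $t_1'$ to $t_2'>t_1'$ is bounded by $M\mathcal P(t_2')/\mathcal P(t_1')$ for every $j\ne0$. Duhamel's formula gives the inhomogeneous estimate and, by induction, the derivative bounds.

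The net rate $\sigma-\mu^2(1+x^2)$ vanishes at $|x|=X$ and decreases at speed at least $1/ML$. This gives the Gaussian bound. So only $|t'-c|\le L^{3/4}$ contributes to the integral. There $x=\pm X+O(ML^{-1/4})$, and the growing eigenvector has $\mathsf a_\parallel=\mathsf a_r\big(\sqrt{(\kappa-1)(1+x^2)}\,e_1-xe_3\big)$.
\end{proof}

We multiply all amplitudes by a cutoff equal to $1$ on the middle half of the slot. The resulting error is negligible.

Let $\W^k$ be the class of real sums, over labels and finitely many $j\ne0$, of terms $\mathsf a\,e^{ij\Theta}$, where $\mathsf a$ is supported in the box and slots and its derivatives are bounded by moderate multiples of $\e^k\sqrt\beta\,\mathcal P$. We realize a transversal amplitude as the curl of $i\e^{1/2}\xi\times\mathsf a\,e^{ij\Theta}/(j|\xi|^2)$. This changes it by a relative amount $O^{1/2-\iota}$. We record two estimates.
\begin{itemize}
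\item[(a)] The linearized operator at $\bar u$ agrees with \eqref{kelvin} up to a relative error $O^{1/2-\iota}$. This remains true if we add to $\bar u$ a field in $\M^{1-\iota}$ with radial component in $\M^1$.
\item[(b)] A divergence-free wave in $\W^k$ has $\xi\cdot\mathsf a=O^{k+1/2-\iota}$. So for divergence-free $\mathsf w_i\in\W^{k_i}$, the nonzero harmonics of $\mathsf w_1\cdot\nabla\mathsf w_2$ lie in $\W^{k_1+k_2-\iota}$. The zero harmonic is the divergence of a tensor in $\M^{k_1+k_2}$.
\end{itemize}

\subsection{Proof of Proposition \ref{pulses}}
Let $H_{Q,\pm}$ be the $t'$-mean of $\frac12\mathsf b_r\mathsf b_\parallel$, including the cutoff. For a vector $T'$ write $T'=\sum_\pm y_{Q,\pm}(T')H_{Q,\pm}$. By Lemma \ref{ode}, $y_{Q,\pm}(T)$ lies in $\M^1$ and is bounded below by $\e\beta$ over a moderate factor. The main wave $\mathsf w_0\in\W^{1/2}$ has amplitudes $\chi_Q\,y_{Q,\pm}(T)^{1/2}\,\mathsf b$. Its mean stress is $T$, up to $\M^{3/2-\iota}$.

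Split the residual into three parts: the nonzero harmonics, the $t'$-mean of the zero harmonic, and the remaining oscillating part. We say that it has \emph{order $k$} if the first part is in $\W^{1+k-\iota}$, the second has the form \eqref{form} with $\mathcal J,e_i\in\M^{1+k}$, and the third is in $\M^{1+k-\iota}$.

The form \eqref{form} is the conservative form of the equations. It is preserved as long as the $t'$-means of the corrections to $\Gamma$ and $W$ are $s$-derivatives of functions in our classes. After adding $\mathsf w_0$ the residual has order $0$, and $\mathcal J\in\M^{1+\iota}$. The following cycle raises the order from $k$ to $k+\iota$.

\emph{Step 1: the mean fluxes} (omitted if $k=0$). Put $T'=-(\mathcal J_1/2s,\mathcal J_2/r)$. Add the waves with amplitudes
\[
\tfrac12\chi_Q\,y_{Q,\pm}(T')\,y_{Q,\pm}(T)^{-1/2}\,\mathsf b,
\]
which lie in $\W^{1/2+k}$. Their cross term with $\mathsf w_0$ cancels $\mathcal J$ to leading order. All earlier wave corrections lie in $\W^{1/2+\iota}$, and $k\ge\iota$, so now $\mathcal J\in\M^{1+k+\iota}$. By (a) and (b), the residual still has order $k$.

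\emph{Step 2: the moments.} We find $t'$-independent $Y_1,\dots,Y_4,\delta p\in\M^{1+k}$ such that, with $(\delta\Gamma,\delta W)=\p_s(Y_1,Y_2)$,
\[
W\delta\Gamma+\Gamma\delta W+e_1=\p_sY_3,\qquad 2W\delta W+\delta p+e_2=\p_sY_4,\qquad \p_s\delta p-2\Om\,\delta\Om+e_3=0 .
\]
This is the linear version of Lemma \ref{repair}. Split the $e_i$ by $\chi_n$, solve the five moment equations on the repair intervals, and integrate from the axis. The weight is kept because $\beta$ increases with $s$.

The terms $\p_tY_{1,2}$ and $\p_zY_{3,4}$, the viscous terms and the transport terms gain a factor $\e$. The quadratic terms gain at least $\e^{1-\iota}$. Now $\mathcal J,e_i\in\M^{1+k+\iota}$, and the other two parts keep their order.

\emph{Step 3: the oscillating part} $\mathsf R$. Using zero-mean primitives, put
\[
\delta u_\theta=-\p_{t'}^{-1}\mathsf R_\theta,\qquad
\delta\psi=-(\phi'\p_{t'})^{-1}\big(r\,\p_{t'}^{-1}\mathsf R_z\big),\qquad
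\delta p=(\phi'\p_{t'})^{-1}\big(2\Om\,\delta u_\theta-\mathsf R_r\big).
\]
The velocity correction is in $\M^{1+k-\iota}$, with radial component in $\M^{2+k}$. It cancels $\mathsf R$, except for the terms in which $\p_r$ replaces $\phi'\p_{t'}$. Those gain $\e^\iota$. Transport, viscosity and the axial pressure gradient gain at least $\e^{1-2\iota}$.

So the oscillating part is now in $\M^{1+k}$. The linear terms have mean zero, and the quadratic ones add $\M^{2+k-2\iota}$ to $\mathcal J$ and $e_i$. The interaction with the waves is in $\W^{1+k-\iota}$.

\emph{Step 4: the nonzero harmonics.} Solve \eqref{kelvin} with minus this part as the source. By Lemma \ref{ode} the correction is in $\W^{1+k-\iota}$. By (a) and (b), the new nonzero harmonics and the new oscillating part have exponent $\frac32+k-2\iota$, and the new $\mathcal J,e_i$ have exponent $\frac32+k-\iota$. The residual has order $k+\iota$.

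\smallskip
A derivative in the original variables costs a fixed power of $d^{-1}$, independent of the cycle. Multiply the swirl, stream function, vector potential and pressure of the $i$th cycle by a cutoff to $d\le d_i$, and sum. If $d_i\to0$ fast enough, then in each $C^m$ the tail after $i$ cycles is $O(d^{ci-C_m})$ for some $c>0$. Comparing with the finite sums shows that the residual is negligible. The stated bounds follow from the classes above. For the last one, write the oscillating part of the stress as $\p_{t'}$ of its primitive. \qed

\section{The construction}\label{construction}
For a profile $(\Om,W)$ on $0\le s\le\sigma$ define
\[
P=\int W,\quad M=\int\Gamma,\quad H=\int W\Gamma,\quad Q=\int(W^2-s\Om^2),\quad E=\int e,\quad X=\int W(e+p).
\]
If $\sigma=\sigma(z,t)$ and $\sigma_t+P_z=0$, then \eqref{JK} gives
\begin{equation}\label{wallflux}
J(\sigma)=-M_t-H_z,\qquad K(\sigma)=-P_t-Q_z-\sigma\,\p_z\big[p(\sigma)\big].
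\end{equation}
All of this is invariant under Galilean changes of frame along the axis.

\subsection{The profiles}
Fix a stable swirl $\Gamma=\gamma(s)$ with $\int_0^1\gamma=1$ that is a multiple of $s^{2/3}$ for $s\ge1/8$. Let $\chi$ be a cutoff supported in $[0,1/8)$ and equal to $1$ near $0$.

\begin{lem}\label{profiles}
There are absolute constants $c_0>0$ and $\fs_0$ with the following property. For every small $\fa>0$ there is a smooth family of stable profiles on $[0,2]$, indexed by $\fs>\fs_0$ and $y\in\mathbb R^6$ with $|y|\le c_0$. Outside $[\frac12,\frac34]$ they are given by
\[
W=0,\qquad \Gamma^2=\gamma^2+\fa^2\chi\,\frac{s^2}{(s+s_b)^2},\qquad s_b=s_b(\fs).
\]
On $[0,1]$ they satisfy
\[
(P,H,M,Q,E)=(0,0,1,-\fs,E(\fs))+(y_1,\dots,y_5),
\]
and $y_6$ is the change of $\int\Om^2$ caused by $y$. As $s_b\to0$ we have $\fs=\frac14\fa^2\log(1/s_b)+O(1)$.
\end{lem}
\begin{proof}
Take a small $w\ne0$ supported in $(\frac12,\frac34)$ with $\int w=\int w\gamma=0$, so that $(\gamma,w)$ is stable. The added term keeps $\Gamma^2$ increasing and $\Om^2$ decreasing where $\chi=1$, and it is $O(\fa^2)$ on $\supp\chi'$. Its contribution to $\int s\Om^2$ decreases from $\infty$ to $0$ as $s_b$ goes from $0$ to $\infty$. This determines $s_b(\fs)$. It changes $M$ by $O(\fa)$.

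The functions $1,w,\gamma$ are linearly independent on $(\frac12,\frac34)$, and so are $1,\gamma/s,\gamma/s^2$. So bumps there adjust $\int W$, $\int W^2$, $\int W\Gamma$, $\int\Gamma$, $\int s\Om^2$ and $\int\Om^2$ freely in a fixed ball.
\end{proof}

Rescale $s$ by $\sigma$, multiply $\Gamma$ by $G$ and $W$ by $G/\sqrt\sigma$, and add a constant $V$ to $W$. For $y=0$ this gives a stable profile on $[0,\sigma]$ with
\begin{equation}\label{moments}
P=V\sigma,\qquad M=G\sigma,\qquad H=PG,\qquad Q=P^2/\sigma-\fs G^2 .
\end{equation}
The \emph{operating state} of level $n$ is the profile with $\sigma=G=1$ in the units of level $n$, with $s_b=e^{-\Lambda}$, and with $V=O(\sqrt\Lambda)$. We choose $\fa$ small and then $\Lambda$ large. In the next subsection, constants do not depend on $\Lambda$ unless we say so.

\subsection{The life of a jet}
Suppose that a jet is in its operating state throughout its window, with $y$ small. We describe what happens in one of its children's cells. We work in the frame that moves with the velocity $V$ of the parent.

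In the parent's units put $s_1=e^{-\Lambda}/1000$ and $G_1=\fa/100$. The \emph{child's units} are $s_1$ for $s$ and $G_1$ for $\Gamma$, with $z$ and $t$ related by the velocity $G_1/\sqrt{s_1}\asymp e^{\Lambda/2}$. We use three nested rectangles $A_1\supset A_2\supset A_3$ of bounded size in $(z,t)$. The unit of time is a fixed fraction of the child's $\tau_n$, so that $A_1$ lies inside the cell.

Fix small constants $\omega_0,V_0>0$. Let $\Phi^{\rm out}$ be the profile $\Om=\gamma/2s-\omega_0$, $W=0$, and put $Z(\sigma)=\int_0^\sigma s(\Om^{\rm out})^2ds$. Let $\Phi^{\rm st}$ be the profile with $\sigma=G=1$, $V=V_0$ and $\fs=\fs_0+1+Z(2)$.

For $0\le\mu\le1$, obtain $\Phi^\mu$ from $\Phi^{\rm st}$ in two steps. Subtract $(1-\mu)(\omega_0,V_0)$ times a cutoff that vanishes for $s\le0.8$ and equals $1$ for $s\ge0.9$. Then restore $P,M,H,Q$ on $[0,1]$ using $y$. These profiles are stable, and $\Phi^0=\Phi^{\rm out}$ on $[0.9,2]$.

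\emph{Birth.} At $s=2$, the profile $\Phi^0$ has smaller $\Gamma$ and larger $\Om$ than the parent has at $s=1000$. So it extends to a stable profile that agrees with the parent's beyond that point. To reach it from the parent's profile, first interpolate $\Gamma$ linearly and then turn on $W$. All intermediate profiles are stable. Let the parameter of this path be a cutoff supported in $A_1$ and equal to $1$ on a neighborhood of $A_2$.

\emph{The wall.} On $A_2$ use $\Phi^\mu$ for $s<1$ and $\Phi^0$ for $s>1$. Here $\mu(z,t)$ is a cutoff supported inside $A_2$ and equal to $1$ near $A_3$. The profile now jumps by $\mu(\omega_0,V_0)$ across a wall at $s=\sigma=1$.

On $A_3$ the wall will move. Outside it we keep $\Phi^{\rm out}$ and its extension. We will keep the contribution of all larger radii to $p$ independent of $z$. So with $\tilde Q=Q+Z(\sigma)$, the fluxes \eqref{wallflux} vanish exactly when
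\begin{equation}\label{laws}
\sigma_t+P_z=0,\qquad P_t+\tilde Q_z=0,\qquad M_t+H_z=0 .
\end{equation}
These hold on $A_2\setminus A_3$, where all five quantities are constant.

\emph{Contraction.} Let $\phi\ge0$ be an even bump, nonincreasing in $|t|$ and equal to $1$ on $[-\frac12,\frac12]$. Let $R$ be large. Take $\mathcal S\in C_c^\infty$ with $\mathcal S''=R^{-1}-1$ on $[-1,1]$ and $R^{-1}-1\le\mathcal S''\le c\,\omega_0$ everywhere, for a small $c$. With a large constant $T_1$ put
\[
\sigma=1+\phi(t/T_1)\mathcal S'',\qquad P=V_0-\p_t\big[\phi(t/T_1)\big]\mathcal S',\qquad \tilde Q=\tilde Q^{\rm st}+\p_t^2\big[\phi(t/T_1)\big]\mathcal S,\qquad G=1 .
\]
Define the inner profile by \eqref{moments}. Then \eqref{laws} holds, and
\begin{equation}\label{fs}
\fs G^2=P^2/\sigma+Z(\sigma)-\tilde Q\ge\fs_0+\tfrac12 ,
\end{equation}
so Lemma \ref{profiles} applies. For $|z|\le1$ and $|t|\le T_1/2$ we have $\sigma=1/R$ and $V=RV_0$.

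\emph{Amplification.} Put $g=2/G_1$. Take $\mathcal G\in C_c^\infty$ with $\mathcal G'=1$ on $[-1,1]$ and $-1/2g\le\mathcal G'\le1$. In the region just described, put
\[
G=1+(g-1)\,\phi(R^2t)\,\mathcal G'\big(R^2(z-Vt)\big),\qquad
H=PG-\sigma(g-1)\,\phi'(R^2t)\,\mathcal G\big(R^2(z-Vt)\big).
\]
Then $M_t+H_z=0$ and $1/2\le G\le g$. The extra term in $H$ corresponds to $y_2=O(R^{-1/2})$, and \eqref{fs} still defines $\fs$.

For $|z|,|t|\le R^{-4}$ the profile is constant. Its $G$ is twice that of the parent, and $\fs=RV_0^2/g^2+O(1)$. Choose $R\asymp\Lambda$ so that $s_b=e^{-\Lambda}$, and set
\[
\lambda=s_1/R .
\]
This is the operating state of the next level. The velocities of the successive frames add up to $O(\sqrt\Lambda)$ in the parent's units, which is tiny in the child's. So the state is attained on the whole window if $\vartheta=\Lambda^{-C}$. We take $\Lambda$ so large that $\vartheta\ge\lambda^{1/10}$ and \eqref{dim} exceeds $D$. All these modifications have compact support in time, so the child disappears again.

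\emph{Friction.} On $A_2$ the jump across the wall is $\mu(\omega,V)$, where $(\omega,V)=(\omega_0,V_0)$ outside $A_3$. We have $\omega>0$. Indeed, where $G=1$ this follows because $\gamma$ increases and $\sigma\le1+c\omega_0$. Where $G\ne1$ it follows because $G\ge1/2$ and $\sigma=1/R$.

We want the wall flux to be
\begin{equation}\label{friction}
(J,K)=\eta\,(2\sigma\omega,V)\qquad\text{on }A_2,
\end{equation}
with $\eta>0$ tiny, depending on $\Lambda$. To get it, subtract $z$-primitives of these two functions from $H$ and $\tilde Q$, and cut the primitives off just outside $A_2$. This is done with $y$, so it does not change the jump.

\emph{The parent.} We use the parent's $y$ to keep its total $P,M,H,Q$, now including the child, at their previous values, with $y_6$ unchanged. In the parent's units the child changes $Q$ by $O(\fa^2)$, and it changes $P,M,H$ by $O(\Lambda^Ce^{-\Lambda/2})$. So this is possible. As a result, the child is not felt at or beyond the parent's wall, and the parent's $y$ does not affect the pressure at the child's wall.

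We also need the annulus between the two walls to dissipate energy on $A_2$. Let $\D^0$ be the integral of $\D$ over this annulus. In the parent's units,
\begin{equation}\label{annulus}
\int\sup_z|\D^0|\,dt\le C\fa^2 .
\end{equation}
To see this, consider first the part of the annulus inside the interval on which the parent's $y$ acts. There $b=0$ and $J=J(\sigma)-\sigma_t(\Gamma(s)-\Gamma(\sigma))$. Moreover $\int\Gamma_s\Om\,ds\le C\fa^2/s_1$ and $\int\sup_z|\sigma_t|\,dt\le Cs_1$. In the rest of the annulus, compute $J$ and $K$ from the parent's wall inward. The terms with $\p_t$ contribute the total variation of $y$, which is $O(\fa^2)$. The terms with $\p_z$ contribute $O(\Lambda^Ce^{-\Lambda/2})$, the ratio of the parent's velocity to the child's. The friction terms are tiny.

Now let the parent's $y_5$ decrease on $A_2$, independently of $z$, at a rate exceeding $\sup_z|\D^0|$ by $\fa^2$ per unit of the child's time. Cut this term off in $A_1\setminus A_2$. By \eqref{annulus}, $|y|$ stays below $c_0/2$ if $\fa$ is small. By \eqref{energy}, the annulus now has $\int\D\,ds\ge c>0$ on $A_2$.

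\emph{Smoothing the walls.} From here on constants depend on $\Lambda$. We do all of the above in every cell, starting from a constant operating state. Then we replace each jump by a monotone interpolation between the inner and outer profiles, in a layer of small fixed relative width $w_0$. This changes the moments and their derivatives by $O(w_0)$, and we apply Lemma \ref{repair}. The repair intervals lie in the operating states of the ancestors.

Since $\sigma_t+P_z=0$, the quantity $D_t(s-\sigma)$ is $O(w_0)$ in the layer. So $\mathcal I$ differs there by $O(w_0)$ from its value \eqref{friction}, which is $\eta(\omega,V/r)$. The shear is
\[
S=S_0+\mu'\big((\omega,V/r)+O(w_0)\big),\qquad 0\le\mu'\le C/w_0,
\]
where $S_0$ is a stable shear parallel to $e_\theta$. We have $\mathcal I\cdot S>0$. The inequality $(\mathcal I^\perp\cdot S)^2<|\mathcal I|^2F\cdot S$ holds at $\mu'=0$ by stability. The term with $\mu'$ adds $O(\mu'w_0)$ to its left side and at least $c\mu'$ to its right side. So it holds throughout. Since $\nu_n\to0$, the layer is weakly admissible for large $n$.

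We have proved the following.

\begin{prop}\label{main}
There is a flow whose derivatives, in the units of each level, are bounded independently of $n$ and of the sequence $\nu_n$, with these properties. At each $(z,t)$ the wall layers divide the $s$-axis into zones. The flow is uniformly stable in the zones. It is uniformly weakly admissible in and near the layers. Every zone except the innermost has $\int\D\,ds\ge c$. The innermost has $|\int\D\,ds|\le C_1$, and $W$ is independent of $s$ near the axis.
\end{prop}
On the overlap $A_2\setminus\supp\mu$ the statement holds whether or not we count the wall.

\subsection{The supply of energy}\label{supply}
By \eqref{energy}, we make the innermost zone dissipate by adding to its $E$ and $X$ functions $E^\sharp$ and $X^\sharp$ with
\begin{equation}\label{supplyeq}
\p_tE^\sharp+\p_zX^\sharp=-\sum_Ir_I .
\end{equation}
Here $r_I\ge0$ is a fixed bump in the units of $I$, supported near $I$ and at least $C_1+2$ on $I$. Equation \eqref{supplyeq} is only imposed off $\Sigma$. This leaves room for a sink on $\Sigma$.

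For $I$ of level $n$ put
\[
c_I(t)=\int r_I\,dz,\qquad \rho_n=\int c_I\,dt\asymp E_n,\qquad
\fm_n=\frac1{\N_n}\Big(1+\sum_{k\ge n}\N_k\rho_k\Big).
\]
The term $1$ is the sink. Note that $\fm_n=\rho_n+\fm_{n+1}\N_{n+1}/\N_n$.

Let $\omega_I(t)$ be a bump of integral one within the lifetime of $I$. Let $\varphi_I(z)$ be a bump of integral one supported in $\vartheta\ell_n(\frac12,1)$. With $\Delta=\lceil4\log_2n\rceil$, define the power drawn by $I$ as
\[
g_I=\sum_{n\le{\rm level}(I')<n+\Delta}c_{I'}\ +\sum_{{\rm level}(I')=n+\Delta}\fm_{n+\Delta}\,\omega_{I'},
\]
where the sums run over $I$ and its descendants. Then $\int g_I\,dt=\fm_n$. Writing $\hat I$ for the parent of $I$, put
\begin{align*}
X^\sharp&=\sum_I\int_{-\infty}^z\big(g_I\varphi_{\hat I}-r_I-(g_I-c_I)\varphi_I\big)\,dz,\\
E^\sharp&=\sum_I\varphi_I\int_{-\infty}^t\Big(g_I-c_I-\sum_{\hat I'=I}g_{I'}\Big)\,dt .
\end{align*}
The terms have compact support, and the sum telescopes to give \eqref{supplyeq}.

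The integrand in $E^\sharp$ is supported in the descendants of level $n+\Delta$, and it has integral zero on each of them. So in the units of level $n$,
\[
|E^\sharp|\le C\,\fm_{n+\Delta}/E_n\le Cn^22^{-\Delta}\le Cn^{-2},
\]
and the same holds for its $z$ derivatives. Each derivative of $E^\sharp$ and $X^\sharp$ is bounded by a power of $n$. We realize $E^\sharp$ through $y_5$ of the jet in $I$, at points of its window that lie outside its children.

The flux $X^\sharp$ is carried by a thin jet on the axis. Let $C_2$ and then $C_3$ be large. With $\fn_0,\fn_1$ from Section \ref{slender}, define in the original units
\[
\Om_0=\fn_0^{C_3}\,2^{\fn_0}\lambda^{-\fn_0},\qquad W_0=C_2\,z/\tau_{\fn_0},\qquad B=\fn_1^{9C_3/20}\,2^{\fn_1}\lambda^{-\fn_1/2},\qquad s_c=B^2/\Om_0^2 .
\]
In the units of level $n$, with $A=n^{C_3}$, we have $B^2s_c\asymp A^{-1/5}$ and $B^3s_c\asymp A^{1/4}$. Let $\chi$ be a cutoff to the region near the axis where $W$ is independent of $s$. Set
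\[
\delta(\Om^2)=\chi\,\frac{\Om_0^2s_c^2}{(s+s_c)^2},\qquad
\delta W=\big(W_0-W|_{s=0}\big)\chi_1(s/s_c)+\upsilon B\,w_1(s/s_c),\qquad
\delta p=-\int_s^\infty\delta(\Om^2).
\]
Here $\chi_1=1$ on $[0,1]$ and vanishes beyond $2$, and $w_1\ge0$ is a bump in $(2,3)$.

For $s\asymp s_c$ we have $a\Gamma_s\asymp B^2/s_c^2$. So the profile is stable if $\upsilon$ is small. In that range $s\Om^2+p\approx-B^2(1+s/s_c)^{-2}$. Hence $X$ changes to leading order by $-c_1\upsilon B^3s_c$, where $c_1=\int w_1(1+x)^{-2}dx$. Take
\[
\upsilon=-X^\sharp/(c_1B^3s_c).
\]
All other changes of $X$, of $E$ and of the five moments are $O(n^CA^{-1/10})$ together with their first derivatives, where $C$ does not depend on $C_3$. Apply Lemma \ref{repair}. For large $C_3$ and $n$, the conclusions of Proposition \ref{main} about the zones and layers persist, with inverse margins bounded by powers of $n$ near the axis. In addition, the innermost zone now has $\int\D\,ds\ge1$.

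We need two facts about the values $j_0,k_0$ of $J/s^2$ and $K/s$ on the axis.

First, $j_0\ge c\,\Om_0$. Indeed, by \eqref{axis}, $j_0/\Om_0^2=m_t+(mW_0)_z$ with $m=1/\Om_0$, up to a relative error $o(1)$. We have $mW_0=C_2zm/\tau_{\fn_0}$, and $m/\tau_{\fn_0}$ is nondecreasing in $|z|$. Also $|m_t|\le Cm/\tau_{\fn_0}$. It suffices to take $C_2>C$.

Second, $k_0=\p_z(B^2)+o(B^2)$ in $C^1_z$. So $k_0$ has exactly one zero $z_1(t)=(1+o(1))\ell(t)$, and it is simple. For large $C_2$ the fluid on the axis crosses it with relative speed $V_1=W_0-z_1'\ge c$.

\subsection{The laminar core}\label{core}
The pulses cannot reach the axis. Near it we need a true solution, whose shear is unstable at its outer edge. Where $k_0\ne0$, the axial shear $b\approx k_0/2\nu_n$ provides the instability. Near $z_1$ we use the swirl instead.

We work in the units of level $n$ and write $\nu=\nu_n$. The parameter $\delta=\delta_n$ will be smaller than every negative power of $n$, and $o(1)$ absorbs such powers. We put $\nu=\delta^{C_4}$ with $C_4$ large. Let
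\[
\zeta=(z-z_1)/\delta,\qquad \varrho=V_1/\delta,\qquad x=\varrho s/\nu,\qquad k_1=\p_zk_0(z_1).
\]
Take a nonincreasing $\mathfrak e(\zeta)\ge2$ with $\mathfrak e'=-1$ for $|\zeta|\le100$, constant for $\pm\zeta\ge101$. We seek a solution $\Phi^L$ of the full axisymmetric equations. On the axis its $W$ and $p$ are to be those of the present flow, and its $\Om$ is to be $e^{\mathfrak e}$ times the present value. We keep the names $W_0,\Om_0$ for the present axis values.

\emph{Expansion in the band $|\zeta|\le100$.} Write $W=W_0+(k_1\delta/\varrho)\tilde W$. The leading equations are
\[
\p_\zeta\Om=4\Om_x+2x\Om_{xx},\qquad \p_\zeta\tilde W-\zeta=2\tilde W_x+2x\tilde W_{xx}.
\]
Their solutions are
\begin{equation}\label{bessel}
\Om=\Om_0e^{\mathfrak e}\mathcal B(x),\qquad \mathcal B(x)=\frac{2J_1(\sqrt{2x})}{\sqrt{2x}},\qquad \tilde W=-\frac{\zeta x}2-\frac{x^2}{16},
\end{equation}
with $J_1$ the Bessel function. On $[0,\frac92]$ we have $\mathcal B>\frac15$ and $-\frac14\le\mathcal B'<0$. At $x=\frac92$ we have $(x\mathcal B)'=J_0(3)<0$.

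Every other term in the equations carries a factor $\delta$, or one of $\nu/\delta$ and $4^{-n}$ (times a moderate factor), which are smaller. These terms are the time derivative at fixed $\zeta$, the variation of the axis data across the band, the transport by $W-W_0$, the pressure of the swirl, and the non-slender terms. Expand the axis data in Taylor series about $z_1$. At each order in $\delta$ we must solve the two linear equations above, with sources that are finite sums of terms $e^{-i\zeta}\zeta^lg(x)$. Matching coefficients gives ordinary differential equations in $x$. Each has a unique smooth solution with a given value at $x=0$. The radial equation then determines $p$.

The coefficients have moderate bounds that do not depend on $\delta_n$ or $\nu_n$. So Lemma \ref{slow} gives a choice of $\delta_n$ for which the sum has negligible residual on $x\le5$. \emph{This fixes $\nu_n$.}

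\emph{Expansion outside the band.} The $\theta$ and $z$ equations determine the Taylor coefficients of $\Om$ and $W$ in $s$ recursively from the axis data. The radial equation determines those of $p$. They are all moderate. By Lemma \ref{slow} there is $w=w_n$, smaller than every power of $\nu$ and with $1/w$ moderate, such that their sum has negligible residual on $s\le3w$. On $98\le|\zeta|\le99$ the two expansions agree up to a negligible error, and we join them by a cutoff.

\emph{The edge.} Let $x_e(\zeta)\in[0,\frac92]$ equal $\frac92$ for $|\zeta|\le20$ and vanish for $|\zeta|\ge90$, with $|x_e'|\le\frac1{10}$. Put $s_e=\nu x_e/\varrho$. For $s_e\le s\le s_e+3w$, the shear $S^L$ has $a>0$ and $\kappa>1$, moderately. For $|\zeta|\le20$ this holds because $\Gamma_s<0$. For $|\zeta|\ge20$ it holds because $b^2\ge\delta^3\nu^{-2}$, while $\Om a\le\delta^{-2}\nu^{-1}$. In particular $|S^L|/r$ has a moderate inverse. Also $\mathcal I^L=\nu S^L$, up to $4^{-n}r$ times a moderate factor.

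\emph{The outer profile.} Let $(\Om_*,W_*)$ be the values of $\Phi^L$ at $s_e$. Then $\Om_*\ge\frac75\Om_0$ and $W_*-W_0=o(\delta^{3/2})$. Put $s_*=\delta^{10}$. Let $\chi_0(\zeta)$ vanish for $|\zeta|\le10$ and equal $1$ for $|\zeta|\ge20$. Define $\Phi^*$ by adding to the present profile
\[
\chi_1(s/s_c)\Big((\Om_*-\Om_0)\frac{s_*}{s+s_*},\ \ W_*-W_0-\chi_0k_0\int_0^s\chi_1(s'/s_*)\,ds'\Big).
\]
This profile is stable, since $a\Gamma_s\ge c/s_*$ for $s\le2s_*$ and the remaining changes of slope are $o(1)$ or have the stable sign.

We join $\Phi^L$ to $\Phi^*$ through their slopes. Set
\[
\p_s\Phi=\big(1-(1-\nu^2)\beta\big)\,\p_s\Phi^L\qquad\text{for }s\le s_e+w,
\]
with $\beta$ as in Section \ref{velocity}. On $[s_e+w,s_e+2w]$ pass by convex combination from $\nu^2\p_s\Phi^L$ to $\p_s\Phi^*$. Beyond that, $\Phi-\Phi^*$ is independent of $s$ and is $o(\nu\delta^{-11})$; we cut it off with $\chi_1(s/s_c)$.

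The five moments, $E$ and $X$ change by $o(1)$ together with their first derivatives. Apply Lemma \ref{repair}, which keeps the axis pressure. The innermost zone still has $\int\D\,ds\ge\frac12$.

\begin{lem}\label{edge}
The resulting flow is weakly admissible for $s_e<s\le2s_2$, where $s_2=\delta^{20}$, and it is stable from $s_e+w$ to the first wall. The margins are moderate, provided that in the first layer we replace $T$ by $T-T^L$ and divide it by $\beta$.
\end{lem}
\begin{proof}
In the first layer $S=\theta S^L$, with $\theta=1-(1-\nu^2)\beta$. Since $\beta$ is monotone, $\Phi-\Phi^L=O(w\beta)$, and its first $(z,t)$ derivatives are $O((w+|\nabla s_e|)\beta)$. Here and below we omit moderate factors independent of $w$.

The fluxes involve one more integration in $s$. So $J/s^2$ and $K/s$ change by $O\big((w+|\nabla s_e|\min(1,w/s))\beta\big)$. Because $s_e\ge0$, we have $|\nabla s_e|=O(\sqrt{s_e})$, and this bound is $O(w^{1/4}\beta)$. Therefore
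\[
T-T^L=(1-\theta)\,\nu S^L+O(rw^{1/4}\beta),
\]
which gives \eqref{cone}. Also $(\mathcal I-\nu F)\cdot S\approx\nu\theta(|S^L|^2-F\cdot S^L)>0$.

At the end of the first layer the shear is stable. From there on, only the condition
\begin{equation}\label{weak}
(J-4\nu s\Om)\,a+Kb>0
\end{equation}
is needed. It is linear in the slopes. So in the second layer it suffices to check it for the slopes of $\Phi^*$, for which $b=\chi_0k_0$ and $0<a\le\delta^{-11}$.

For $s_e+2w\le s\le2s_2$ the profile is $(\Om_*,W_*)$ to high accuracy. So $J_s\approx2sj_*$ and $K_s\approx k_*$, where $j_*,k_*$ are the expressions \eqref{axis} for $(\Om_*,W_*)$. On the support of $x_e$, \eqref{bessel} gives
\[
j_*\approx\varrho\,\Om_*\big(1-(\log\mathcal B(x_e))'\big),\qquad
k_*\approx k_1\delta\big(\zeta+\tfrac12x_e+x_e'(\tfrac12\zeta+\tfrac18x_e)\big),
\]
and at the edge $K/s\approx k_1\delta(\zeta+x_e/4)$. Elsewhere $j_*\ge cj_0$ and $k_*\approx k_0$. Thus $J>0$ everywhere, and $K/s$ is a positive multiple of $k_0$, bounded below, for $|\zeta|\ge10$.

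For $|\zeta|\ge20$ we get $Kb\ge\delta^3s$, which exceeds $4\nu s\Om a$. For $|\zeta|\le20$ we have $Kb\ge0$. There $J=4\nu s^2a^L>4\nu s\Om$ at the edge, because $\Gamma_s<0$. This inequality persists, because $J_s\approx2s\varrho\Om\ge9\nu\Om$. This proves \eqref{weak}.
\end{proof}
The same computation shows that on $[s_2,2s_2]$ we have $\D\ge\delta^C$, with $C$ independent of $C_4$. It also shows that $\int_0^{2s_2}|\D|\,ds=o(1)$.

\subsection{Estimating the force}
In each zone take a cutoff $\chi^e$ that equals $1$ near the two ends and is supported where we already know that $\D>0$. At the axis it passes from $1$ to $0$ on $[s_2,2s_2]$. Choose its support so thin that $\int(1-\chi^e)\D\,ds\ge c$. Let
\[
\tilde\D=\chi^e\D+(1-\chi^e)\,\frac{\int(1-\chi^e)\D\,ds}{\int(1-\chi^e)\,ds}.
\]
Then $\tilde\D-\D=\p_s\mathcal F$ with $\mathcal F$ supported inside the zone. Where two divisions into zones are available, combine the two choices by a partition of unity in $(z,t)$.

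For $s\ge s_2$ we have $\tilde\D\ge\delta^C$ and $F\cdot S\le\delta^{-C}$. So $\tilde\D>2\nu F\cdot S$ once $C_4$ is large. By Lemma \ref{radial} we obtain a flow that is weakly admissible for all $s>s_e$. By Lemma \ref{shear} we make it admissible. This last step changes nothing near the edge, where $\kappa>1$ already.

We check the hypothesis of Proposition \ref{pulses}. Let $\chi^L$ be a cutoff equal to $1$ for $s\le s_e+2w$ and to $0$ for $s\ge s_e+3w$. Let $p^\flat=O^2$ be the difference between the pressure of $\Phi^L$ and its slender pressure. Take the stress $T-\chi^LT^L$ and the pressure $\bar p=p+\chi^Lp^\flat$.

Because $\Phi^L$ solves the full equations, the fluxes $(2sT^L_\theta,rT^L_z)$ equal $\p_z\mathcal Y$, where, in the original units,
\[
\mathcal Y=\int_0^s\big(-\Gamma^L_z,\ p^\flat-W^L_z\big)\,ds .
\]
So the residual has the form \eqref{form} with
\[
(e_1,e_2)=\big(-\Gamma_z,\ \chi^Lp^\flat-W_z\big)-\p_s(\chi^L\mathcal Y),
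\]
and with the additional flux $\chi^L_z\mathcal Y$. These terms and the radial residual are $O^2$. Where $\chi^L=1$ they are differences between expressions in $\Phi$ and in $\Phi^L$, so they lie in $\M^2$. Elsewhere $\beta=1$. Thus Proposition \ref{pulses} applies.

Finally, multiply the swirl, the stream function, the vector potentials and the pressure by a cutoff to $d\le d_0$, with $d_0$ small. We get a divergence-free $u$ and a pressure $p$, compactly supported in $\mathbb R^3\times(0,\infty)$ and smooth off $\Sigma$. Let $f$ be their residual off $\Sigma$. Every derivative of $f$ is $O(d^k)$ for all $k$, and $d\le C\operatorname{dist}(\cdot,\Sigma)^c$. So $f$, extended by zero on $\Sigma$, lies in $C_c^\infty(\mathbb R^3\times(0,\infty))$.

\subsection{Proof of Theorem \ref{thm}}
Put $U_n=2^n\lambda^{-n/2}$. In the window of each cell of level $n$, the mean swirl velocity at $s\asymp\lambda^n$ is comparable to $U_n$. This proves (i).

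Where $d\asymp\lambda^n$ we have $|u|^2+|p|\le2^{o(n)}U_n^2$. At each time this region has volume $O(\lambda^n\ell_n)$, so it holds energy at most $2^{o(n)}E_n$. These bounds are summable, so $u\in C_tL^2_x$. The region is present for a total time $O(\N_n\tau_n)$. Its contribution to $\iint(|u|^3+|p|^{3/2})$ is therefore at most $2^{o(n)}\ell_n$, which is also summable.

For each cell $I$ of level $n$ take a cutoff $\chi_I(s,z,t)$, a product of three factors at the scale of $I$, as follows.
\begin{itemize}
\item The factors in $z$ and $t$ equal $1$ on $I$ and on the supports of $r_I$ and $\varphi_I$. They are supported in a fixed multiple of $I$.
\item The factor in $s$ passes from $1$ to $0$ inside the wall layer of the parent $\hat I$.
\end{itemize}
These cutoffs have disjoint supports, and $\chi^{(n)}=\sum_I\chi_I$ equals $1$ near $\Sigma$.

Test the equation against a test field times $1-\chi^{(n)}$. The terms containing derivatives of $\chi^{(n)}$ are at most
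\[
2^{o(n)}\,\N_nE_n\,\tau_n\lambda^{-n/2}\longrightarrow0 .
\]
The same argument applies to the divergence condition. So \eqref{NS} holds in the sense of distributions.

The energy entering $I$ is
\[
\mathfrak f_I=\iint\Big(\tfrac12|u|^2(\p_t\chi_I+\Delta\chi_I)+\big(\tfrac12|u|^2+p\big)\,u\cdot\nabla\chi_I\Big)\,dx\,dt .
\]
We claim that
\begin{equation}\label{flux}
\mathfrak f_I=2\pi\,\fm_n+O(E_n).
\end{equation}
We integrate first in $\theta$ and use Proposition \ref{pulses}. In the units of level $n$, all corrections to the flow contribute $o(1)$, with one exception. This is the term $\mathsf w_r\,\mathsf w\cdot\bar u$ in the radial flux. After an integration by parts in time, it contributes the work of the stress $T$, up to $o(1)$.

The radial flux is evaluated in a wall layer. There the flow, $\mathcal I$, $S$ and hence $T$ are bounded. So it contributes $O(E_n)$. The terms with $\p_t\chi_I$ and $\Delta\chi_I$ also contribute $O(E_n)$, since $E$ is bounded.

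The axial flux is $X^\sharp+O(1)$, because the modifications made after Section \ref{supply} changed $X$ by $o(1)$. On the left of $I$, $X^\sharp$ is $O(1)$. On the right of $I$, between the supports of $\varphi_I$ and $\varphi_{\hat I}$, it is $-g_I+O(1)$. Since $\int g_I\,dt=\fm_n$ and $dx=ds\,d\theta\,dz$, we obtain \eqref{flux}.

Now $\N_n\fm_n\to1$ and $\N_nE_n\to0$. Hence
\[
\sum_{{\rm level}(I)=n}\mathfrak f_I\,\delta_{t_I}\ \rightharpoonup\ \mu,
\]
where $\mu$ is the measure on $\T$ that gives mass $2\pi/\N_n$ to each cell of level $n$. It is nonzero and has no atoms.

Off $\Sigma$ the local energy equality holds. Multiplying it by $1-\chi^{(n)}$ gives
\[
\iint|\nabla u|^2(1-\chi^{(n)})=\iint f\cdot u\,(1-\chi^{(n)})-\sum_I\mathfrak f_I .
\]
By Fatou's lemma $\nabla u\in L^2_{t,x}$. Since $u(t)$ is smooth for $t\notin\T$, we get $u\in L^2_tH^1_x$.

Next multiply the local energy equality by $\varphi\,(1-\chi^{(n)})$, where $\varphi$ is a test function. In the terms containing derivatives of $\chi_I$, we may replace $\varphi$ by $\varphi(0,t_I)$. Indeed, $\varphi$ oscillates by $O(\ell_n)$ on $\supp\chi_I$, while the absolute values of the integrands have total integral at most $2^{n+o(n)}$. The product tends to zero, as does the term with $\nabla\varphi\cdot\nabla\chi^{(n)}$. Letting $n\to\infty$ gives (ii).

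The global balance follows from (ii), the compact support, and the continuity of $u$ in $L^2$. The dimension of $\T$ is \eqref{dim}, which exceeds $D$. \qed

\end{document}
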